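# The Hall algebra of a quiver with potential: integration over finite fields and quantum cluster varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller, Yang and Zhou showed that the derived Hall algebra of one 3-spherical object maps onto a one-dimensional torus. This was the first case of an expected link between Hall algebras of 3-Calabi–Yau categories and quantum cluster varieties. We establish the link for every quiver or species with potential over every finite field. We construct a homomorphism from Toën's Hall algebra of the whole 3-Calabi–Yau category to the quantum torus, and recover the quantum cluster variety from it. We also obtain a multiplicative quantum cluster character with no acyclicity assumption. For a nondegenerate potential, its image lies between the quantum cluster algebra and the quantum upper cluster algebra.

## 1. Introduction

### 1.1. Setting

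Let $k=\mathbb F_q$ have characteristic $p$, and put $v=\sqrt q$. Let $l=\prod_{i\in I}k_i$ be a finite product of finite extensions of $k$, with idempotents $1_i$. Put $d_i=[k_i:k]$, $q_i=q^{d_i}$ and $v_i=v^{d_i}$.

A *species with potential* is a finite $l$-bimodule $A$, on which $k$ acts centrally, together with an element $W\in\prod_{n\ge2}A^{\otimes_l n}$. If all $d_i=1$, this is a quiver with a formal potential. In general it becomes one over a finite extension $k'$ of $k$, and only the cycles in $W$ matter.

The Ginzburg dg algebra $\Gamma$ [Gi, KY] is the completed tensor algebra over $l$ of
$$G=A\oplus A^*\oplus lt,\qquad \deg A=0,\quad \deg A^*=-1,\quad \deg t=-2 .$$
Over $k'$, with $a$ running through the arrows, its differential is
$$da=0,\qquad da^*=\partial_aW,\qquad dt=\sum_a[a,a^*].$$
These formulas do not depend on the choice of arrows and are Galois equivariant, so they descend to $k$. If $W$ is a finite sum, we also allow $\Gamma$ to be the uncompleted algebra.

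Let $\mathcal D$ be the derived category of left dg $\Gamma$-modules with finite-dimensional total cohomology. It is 3-Calabi–Yau [Ke1, KY]. Let $S_i=k_i$ be the simple module at $i$. An object $M$ has a dimension vector $[M]\in\mathbb Z^I$. The Euler form $\chi$, computed over $k$, is a skew-symmetric form on $\mathbb Z^I$. Put
$$\chi_{\le r}(M,N)=\sum_{n\le r}(-1)^n\dim\operatorname{Ext}^n(M,N).$$

Toën's Hall algebra $\mathcal H$ [To, XX] has a $\mathbb C$-basis $u_M$ indexed by the isomorphism classes in $\mathcal D$. In the normalization of [KS], its product is
$$u_Mu_N=q^{-\chi_{\le0}(M,N)}\sum_{\alpha\in\operatorname{Ext}^1(M,N)}u_{E_\alpha},$$
where $N\to E_\alpha\to M\xrightarrow{\alpha}N[1]$ is a triangle. The quantum torus $\mathbb T$ has basis $x^\gamma$, $\gamma\in\mathbb Z^I$, with $x^\gamma x^{\gamma'}=v^{-\chi(\gamma,\gamma')}x^{\gamma+\gamma'}$.

### 1.2. Results

**Theorem A.** *For every species with potential over every finite field, there is a complex-valued function $w$ on the isomorphism classes of $\mathcal D$ such that*
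$$\textstyle\int:\mathcal H\to\mathbb T,\qquad u_M\mapsto w(M)\,x^{[M]}$$
*is a homomorphism of unital algebras. If $1_iA1_i=0$, then $w(S_i[n])=v_i$ for all $n$. In particular, $\int$ is surjective if there are no loops.*

For finite $W$, the weight $w(M)$ is a power of $v$ times a Frobenius trace on the vanishing cycles of an explicit polynomial. The same weights serve for the Ringel–Hall algebras of all hearts in $\mathcal D$.

In Theorems B and C, the algebra $\Gamma$ is completed and $A$ has no loops or 2-cycles. Let $J=H^0\Gamma$ be the Jacobian algebra, which may be infinite-dimensional. Let $\mathcal A\subset\mathcal D$ be the heart of finite-dimensional $J$-modules. Seeds are modelled by *reachable hearts*, obtained from $\mathcal A$ by simple tilts (§5).

**Theorem B.** *Let $\mathcal H^{\rm sph}\subset\mathcal H$ be the subalgebra generated by all $u_{S_i[n]}$.*

1. *If $(T_i)$ are the simple objects of a reachable heart, then the $u_{T_i[n]}$ also generate $\mathcal H^{\rm sph}$, and $w(T_i[n])=v_i$.*
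2. *The map $\int$ identifies $\mathbb T$ with the quotient of $\mathcal H^{\rm sph}$ by the relations $yz=q^{-\chi(\gamma,\gamma')}zy$, for $y,z$ homogeneous of degrees $\gamma,\gamma'$.*
3. *The coordinate systems $(x^{[T_i]})$ of adjacent hearts differ by the Fock–Goncharov quantum mutation, after conjugation by the integral of the torsion class of the tilt.*

Now extend $b_{ij}=-\chi(S_i,S_j)/d_i$ to a compatible pair $(\tilde B,\lambda)$ [BZ]. Thus $L=\mathbb Z^{\tilde I}$ has a basis $(e_i)$ with $\tilde I\supset I$, the form $\lambda$ on $L$ is skew-symmetric, and $\tilde B:\mathbb Z^I\to L$ satisfies $\lambda(\tilde B[S_j],e_i)=d_j\delta_{ij}$. Let $\mathbb T_L$ be the quantum torus with $X^mX^{m'}=v^{\lambda(m,m')}X^{m+m'}$. We embed $\mathbb T$ in it by $x^\gamma=X^{\tilde B\gamma}$. Let $\mathsf A\subset\mathsf U\subset\mathbb T_L$ be the quantum cluster algebra and upper cluster algebra at $v=\sqrt q$, with frozen variables inverted.

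A *presentation* is a map $f:P_1\to P_0$ of finitely generated projective $J$-modules whose cokernel $C_f$ is finite-dimensional. Put
$$g_f(V)=\dim\operatorname{Hom}(P_0,V)-\dim\operatorname{Hom}(P_1,V).$$
The *Hall algebra of presentations* $\mathcal H^{\rm pr}$ has a basis $[f,m]$. Here $f$ is taken up to homotopy equivalence, and $m\in L$ satisfies $\lambda(m,\tilde B-)=g_f$. The product is
$$[f,m]\,[f',m']=v^{\lambda(m,m')}\operatorname*{Av}_{h\in\operatorname{Hom}(P_1,P_0')}[f_h,\,m+m'],\qquad f_h=\begin{pmatrix}f&0\\h&f'\end{pmatrix}.$$
The symbol Av denotes the average for Haar measure. It is a finite average, because the class of $f_h$ depends only on the image of $h$ in $\operatorname{Hom}(P_1,C_{f'})$. The product is associative, because both triple products are the average over all block triangular $3\times3$ matrices with the given diagonal.

**Theorem C.** *Define the quantum cluster character by the sum over submodules*
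$$X_{f,m}=\sum_{U\subset C_f}w(C_f/U)\;v^{-g_f(C_f/U)}\;X^{m+\tilde B[C_f/U]}.$$

1. *The map $[f,m]\mapsto X_{f,m}$ is an algebra homomorphism $X:\mathcal H^{\rm pr}\to\mathbb T_L$.*
2. *If a quantum seed is reached by an admissible mutation sequence (§6.2), then each of its cluster monomials is some $X_{f,m}$.*
3. *Every $X_{f,m}$ is a Laurent polynomial in every such seed.*

*Hence, if $W$ is nondegenerate, meaning that all sequences are admissible, then*
$$\mathsf A\subset X(\mathcal H^{\rm pr})\subset\mathsf U .$$
*If moreover $\mathsf A=\mathsf U$, the quantum cluster algebra is a quotient of $\mathcal H^{\rm pr}$.*

For quivers, admissibility means that the mutations of [DWZ] along the sequence create no 2-cycles [KY]. Rigid potentials are nondegenerate. For any quiver without loops or 2-cycles, any finite set of sequences is admissible for some potential over a finite field of any prescribed characteristic [DWZ, §§7–8].

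### 1.3. Previous work

Kontsevich and Soibelman [KS] constructed an integration map on the *motivic* Hall algebra of a 3-Calabi–Yau category in *characteristic zero*. Their construction needs orientation data, studied for quivers by Davison [Da1]. It also needs an integral identity, proved by Lê [Lê] and Nicaise–Payne [NP]. It does not give Theorem A: spreading out treats a bounded family of objects, and discards a set of primes that depends on the family.

Over finite fields, Reineke [Re] integrated Hall algebras of hereditary categories. Mozgovoy [Mo] twisted this map by a suitably homogeneous potential, and Fei [Fe] applied it to mutations. That map is defined on a subalgebra of the Hall algebra of the path algebra. For $\mathcal H$ itself, the only earlier case I know is the one-vertex quiver of Keller–Yang–Zhou [KYZ, §6], whose introduction describes the general problem.

Multiplicative quantum cluster characters and Hall algebra realizations were known for *acyclic* valued quivers [Qi1, Ru, BR, DXZ, FPZ], most recently in [FZ, SXX]. For general quivers, Efimov [Ef] and Davison [Da2] expressed quantum cluster *monomials* through vanishing cycles over $\mathbb C$, following Nagao [Na]. Theorem C gives a character on all presentations, with a multiplication formula and the Laurent property. It allows oriented cycles and skew-symmetrizable matrices.

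We take from [KS] the idea of weighting an object by the vanishing cycles of a Chern–Simons function. Their cyclic minimal models use characteristic zero. We work instead with arbitrary finite-dimensional dg modules, and prove quasi-isomorphism invariance using polynomial symmetries with no denominators. We make no claim about general 3-Calabi–Yau categories, such as those of projective threefolds.

## 2. Vanishing cycle numbers

Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. Fix a nontrivial additive character $\psi$ of $k$, with Artin–Schreier sheaf $\mathcal L$. Fix an element $\sigma$ of the absolute Galois group of $k((\varpi))$ lifting the geometric Frobenius.

For a $k$-variety $Y$, let $R\Psi$ be the nearby cycle functor of $Y\times\operatorname{Spec}k[[\varpi]]$. We use the following standard facts.

* It preserves bounded constructible complexes [De2, Th. finitude, 3.2].
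* It commutes with smooth pull-back and proper push-forward [De1].
* It commutes with external tensor products [Il, Théorème 4.7].

These compatibilities are Galois equivariant. The element $\sigma$ gives nearby cycles a Frobenius structure, to which Grothendieck's trace formula applies.

Let $f$ be a function on $Y$, let $j:U\to Y$ be locally closed, and let $y\in Y(k)$. Following the pattern of Laumon's local Fourier transform [La], put
$$\phi_U(f,y)=\operatorname{Tr}\bigl(\sigma,\ R\Psi(j_!\mathcal L(f/\varpi))_{\bar y}\bigr),\qquad \phi=\phi_Y .$$
The facts above give four rules.

* **(V1)** The number $\phi_U$ is additive in $U$.
* **(V2)** If $\pi:Y'\to Y$ is smooth, then $\phi_{\pi^{-1}U}(f\pi,y')=\phi_U(f,\pi y')$. On a smooth variety, $\phi(0,y)=1$.
* **(V3)** If $\pi$ is proper and is an isomorphism over $U$, then $\phi_U(f,y)=\sum_{y'\in\pi^{-1}(y)(k)}\phi_{\pi^{-1}U}(f\pi,y')$.
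* **(V4)** We have $\phi(f\boxplus f',(y,y'))=\phi(f,y)\,\phi(f',y')$.

**Lemma 2.1.** *If $Y$ is smooth and $df(y)\neq0$, then $\phi(f,y)=0$.*

*Proof.* By (V2), we may assume that $f$ is the coordinate $z$ on $\mathbb A^1$. The morphism $(z,z')\mapsto z+\varpi z'$ is smooth over $k[[\varpi]]$, and is the first projection on the special fibre. It pulls $\mathcal L(z/\varpi)$ back to $\mathcal L(z/\varpi)\boxtimes\mathcal L(z')$. The second factor is lisse over $k[[\varpi]]$. Taking traces gives $\phi(f,y)=\phi(f,y)\psi(z')$ for every $z'\in k$. ∎

The next lemma is the integral identity. It can be deduced from Richarz's theorem on hyperbolic localization [Ri]. We give a direct proof by blow-ups, in the spirit of [DM].

**Lemma 2.2.** *Let $f$ be a polynomial on a vector space $V_+\oplus V_0\oplus V_-$ with $f(sx,z,s^{-1}y)=f(x,z,y)$ identically in $s$. Then, for $z\in V_0(k)$,*
$$\sum_{x\in V_+(k)}\phi\bigl(f,(x,z,0)\bigr)=q^{\dim V_+}\,\phi(f|_{V_0},z).$$

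*Proof.* First suppose that a function $F$ on $Y\times\mathbb A^1$ is pulled back from $Y$, and let $U\subset Y$ be locally closed. At a point $(y,0)$, both $\phi_{U\times\mathbb A^1}$ and $\phi_{U\times0}$ equal $\phi_U(F,y)$, by (V2) and (V3). Hence
$$\phi_{U\times\mathbb G_m}\bigl(F,(y,0)\bigr)=0. \tag{2.1}$$

On $\{y=0\}$, the function $f$ does not depend on $x$. So this closed subset contributes exactly the right-hand side of the lemma. We must show that $\{y\ne0\}$ contributes zero.

Blow up $\{y=0\}$. By (V3), the contribution splits into a sum over the rational lines in $V_-$. Fix such a line, and an affine hyperplane $H\not\ni0$ of $V_-$ meeting it in a point $e_0$. The corresponding chart is $y=se$ with $e\in H$. In this chart,
$$f(x,z,se)=f(sx,z,e)=:F(sx,\zeta),\qquad \zeta=(z,e).$$
Put $\zeta_0=(z,e_0)$. It suffices to show that
$$\sum_{x\in V_+(k)}\phi_{\{s\ne0\}}\bigl(F(sx,\zeta),\,(x,\zeta_0,0)\bigr)=0. \tag{2.2}$$

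Consider $F(\xi,\zeta)$ on the space with coordinates $(\xi,\zeta,s)$, where $\xi\in V_+$. By (2.1), its number $\phi_{\{s\neq0\}}$ at $(0,\zeta_0,0)$ is zero. Blow up $\{\xi=s=0\}$. By (V3), the sum over the rational points of the fibre
$$\mathbb P(V_+\oplus k)=V_+\sqcup\mathbb P(V_+)$$
is zero. The chart $\xi=sx$ shows that $V_+$ contributes the left side of (2.2).

Near a point of $\mathbb P(V_+)$, use coordinates $\xi=re'$ and $s=r\tau$, with $e'$ in an affine hyperplane of $V_+$. The function does not depend on $\tau$. The open set is $\{r\ne0,\ \tau\ne0\}$, and the point has $\tau=0$. By (2.1), it contributes zero. This proves (2.2). ∎

## 3. Finite-dimensional dg modules

A *model* is a finite-dimensional dg $\Gamma$-module. In the completed case we require that $G$ acts nilpotently.

For a finite-dimensional graded $l$-module $M$, put
$$R(M)=\operatorname{Hom}^1_l(M,M)\oplus\operatorname{Hom}^0_l(G\otimes_lM,M).$$
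We write its points as $(\delta,a,a^*,t)$, with components of degrees $1,0,-1,-2$. Brackets denote supercommutators. The dg module structures on $M$ are the solutions, nilpotent in the completed case, of
$$\delta^2=0,\qquad[\delta,a]=0,\qquad[\delta,a^*]=\partial_aW,\qquad[\delta,t]=\sum_a[a,a^*]. \tag{3.1}$$

For models $M,N$, put
$$\mathsf C^n(M,N)=\operatorname{Hom}^n_l(M,N)\oplus\operatorname{Hom}_l^{n-1}(G\otimes_lM,N).$$
Then
$$R(N\oplus M)=\mathsf C^1(M,N)\oplus\bigl(R(N)\oplus R(M)\bigr)\oplus\mathsf C^1(N,M). \tag{3.2}$$
For $\beta\in\mathsf C^1(M,N)$, let $E_\beta$ be the point $(\beta,N,M,0)$.

**Lemma 3.1.** *There is a differential on $\mathsf C^\bullet(M,N)$ with cohomology $\operatorname{Ext}^\bullet_{\mathcal D}(M,N)$. The point $E_\beta$ is a model if and only if $\beta$ lies in the space $Z^1(M,N)$ of cocycles. In that case $0\to N\to E_\beta\to M\to0$ has class $\pm[\beta]$. Every object of $\mathcal D$ is isomorphic to a model.*

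*Proof.* Let $\Omega$ be the kernel of $\Gamma\otimes_lM\to M$. The map
$$\gamma\otimes y\otimes m\mapsto\gamma y\otimes m-\gamma\otimes ym$$
identifies $\Gamma\otimes_lG\otimes_lM$ with $\Omega$ as a graded module. This is the standard resolution over a tensor algebra. In the completed case it follows by dévissage from $\Gamma=l\oplus(\Gamma\otimes_l G)$.

Since $\Gamma$ lies in degrees $\le0$, filtering by the degrees of the generators shows that $\Omega$ and $\Gamma\otimes_lM$ are cofibrant. So the cone of $\Omega\to\Gamma\otimes_lM$ is a cofibrant resolution of $M$. Applying $\operatorname{Hom}_\Gamma(-,N)$ to it gives $\mathsf C^\bullet(M,N)$.

An element $\beta$ is a pair of $\Gamma$-linear maps $\eta:\Gamma\otimes_lM\to N$ and $\theta:\Omega\to N$, of degrees $1$ and $0$. As a graded module,
$$E_\beta=\bigl(N\oplus(\Gamma\otimes_lM)\bigr)/\{(-\theta y,y):y\in\Omega\}.$$
It is a dg module exactly when the operator $\left(\begin{smallmatrix}d&\eta\\0&d\end{smallmatrix}\right)$ descends to this quotient and has square zero. These conditions say $\eta|_\Omega=d\theta-\theta d$ and $d\eta+\eta d=0$, which are the cocycle equations. This push-out description also identifies the class of the extension.

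It follows that the objects isomorphic to models are closed under extensions. They include all shifts of finite-dimensional $H^0\Gamma$-modules. (In the completed case these are nilpotent, because the arrows lie in the Jacobson radical.) By truncation, they include every object. ∎

The complex $\mathsf C^\bullet$ commutes with finite extension of scalars. So the Calabi–Yau symmetry $\dim\operatorname{Ext}^n(M,N)=\dim\operatorname{Ext}^{3-n}(N,M)$ for species follows from the case of quivers.

The shape of $G$ gives $\dim\mathsf C^n(M,N)=\dim\mathsf C^{3-n}(N,M)$. Put
$$\kappa(M,N)=\sum_{n\le1}(-1)^n\dim\mathsf C^n(M,N).$$
This is bilinear in the underlying graded $l$-modules, and
$$\kappa(M,N)-\kappa(N,M)=\chi(M,N),\qquad \dim(\mathsf C^1/Z^1)=\chi_{\le1}(M,N)-\kappa(M,N). \tag{3.3}$$

### The Chern–Simons function

For the rest of this section, $W$ is finite and $\Gamma$ is uncompleted. Define a polynomial on $R(M)$, using the supertrace over $k$:
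$$\mathcal W=\operatorname{str}\Bigl(W(a)-\sum_aa^*[\delta,a]-t\delta^2\Bigr).$$
We compute over $k'$, using
$$\operatorname{str}([\delta,y]z)=-(-1)^{|y|}\operatorname{str}(y[\delta,z]),\qquad[\delta,[\delta,y]]=[\delta^2,y].$$
The first variation of $\mathcal W$ is
$$\operatorname{str}\Bigl(\sum_a(\partial_aW-[\delta,a^*])\dot a-\sum_a\dot a^*[\delta,a]-\dot t\delta^2+\bigl([\delta,t]-\sum_a[a,a^*]\bigr)\dot\delta\Bigr).$$
Thus *the critical points of $\mathcal W$ are exactly the solutions of* (3.1).

We construct three families of automorphisms of $R(M)$ that fix $\delta$ and preserve $\mathcal W$.

**Type 1.** Let $a\mapsto h_a$ be a bimodule map $A\to\operatorname{End}_k^{-1}(M)$, and put $a'=a+[\delta,h_a]$. For a cycle $a_1\cdots a_n$, telescoping gives
$$\operatorname{str}(a'_1\cdots a'_n-a_1\cdots a_n)=\sum_j\operatorname{str}\bigl(h_{a_j}[\delta,\,a_{j+1}\cdots a_na'_1\cdots a'_{j-1}]\bigr).$$
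Expand by the Leibniz rule, substitute $[\delta,a]=[\delta,a']-[\delta^2,h_a]$, and rotate under the supertrace. Summing over the cycles of $W$, we obtain
$$\operatorname{str}\bigl(W(a')-W(a)\bigr)=\operatorname{str}\Bigl(\sum_aB_a[\delta,a']+B\delta^2\Bigr).$$
Here $B_a$ and $B$ are noncommutative polynomials in $\delta,a,h$, and each of their monomials contains an $h$. Put
$$a^{*\prime}=a^*+B_a,\qquad t'=t+B+\sum_a[h_a,a^*].$$
Since $\operatorname{str}(a^*[\delta^2,h_a])=-\operatorname{str}([h_a,a^*]\delta^2)$, this substitution preserves $\mathcal W$.

**Type 2.** For a bimodule map $a^*\mapsto h_a$ from $A^*$ to $\operatorname{End}_k^{-2}(M)$, put
$$a'=a,\qquad a^{*\prime}=a^*+[\delta,h_a],\qquad t'=t+\sum_a[a,h_a].$$
This preserves $\mathcal W$, since $\operatorname{str}([\delta,h_a][\delta,a])=-\operatorname{str}([a,h_a]\delta^2)$.

**Type 3.** For $h\in\operatorname{End}_l^{-3}(M)$, replace $t$ by $t+[\delta,h]$. This preserves $\mathcal W$, since $[\delta,\delta^2]=0$.

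All three substitutions are triangular for the order $\delta,a,a^*,t$, so they are automorphisms. Their construction is multilinear in the arrows and linear in $W$. It therefore commutes with changes of arrows and with the Galois action, so the automorphisms are defined over $k$.

**Lemma 3.2.** *Let $M$ be an acyclic model, and let $M_0$ be the same complex with $G$ acting by zero. For every model $N$ and every $\beta\in Z^1(M,N)$, some automorphism of $R(N\oplus M)$ preserving $\mathcal W$ takes $E_\beta$ to $N\oplus M_0$.*

*Proof.* As a complex of $l$-modules, $M$ is contractible. After an $l$-linear conjugation, we may therefore assume that $\delta$ is block diagonal.

Let $\mathfrak I$ be the space of $k$-linear endomorphisms of $N\oplus M$ that vanish on $N$. It is a two-sided ideal in the algebra of endomorphisms preserving $N$. With the differential $[\delta,-]$, it is a contractible complex of $l$-bimodules.

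The points $E_\beta$ and $N\oplus M_0$ are both critical and have the same $\delta$. Their other components are congruent modulo $\mathfrak I$. These properties persist if we move the first point by an automorphism of type 1, 2 or 3 with $h$ taking values in $\mathfrak I$.

By (3.1), the difference of the $a$-components is closed in $\mathfrak I$, hence exact. Remove it by an automorphism of type 1. Now $\partial_aW$ has the same value at both points, so the difference of the $a^*$-components is closed. Remove it by type 2. The difference of the $t$-components is then closed, and type 3 removes it. ∎

## 4. Proof of Theorem A

**Proposition 4.1.** *For any $W$, there is a complex-valued function $\phi$ on isomorphism classes of models with the following properties.*

* (a) $\sum_{\beta\in Z^1(M,N)}\phi(E_\beta)=q^{\dim\mathsf C^1(M,N)}\phi(M)\phi(N)$.
* (b) *If $M$ is acyclic, then $\phi(E_\beta)=\phi(N\oplus M_0)$ for all $\beta\in Z^1(M,N)$.*
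* (c) *If $P$ is a shift of the complex $k_i\xrightarrow{1}k_i$, with $G$ acting by zero, then $\phi(P)=q^{c_i}$, where $c_i=\dim_k1_iA1_i$.*
* (d) *We have $\phi(0)=1$, and $\phi(S_i[n])=1$ if $c_i=0$.*

*Proof.* First let $W$ be finite, and put $\phi(M)=\phi(\mathcal W,M)$.

Rescaling the summand $N$ preserves $\mathcal W$ and acts on (3.2) with weights $1,0,-1$. So (a) follows from Lemma 2.2, Lemma 2.1 and (V4). Property (b) follows from Lemma 3.2. In (d), the space $R(M)$ is a point.

For (c), let $a_0,a_1$ be the actions on the two terms of $P$. On the open set where $\delta$ is invertible, use the coordinates
$$\delta,\qquad a_0,\qquad y=a_0-\delta^{-1}a_1\delta,\qquad \xi=a^*\delta .$$
The variables $y$ and $\xi$ lie in dual spaces of dimension $c_i$. We have
$$\pm\mathcal W=\operatorname{tr}W(a_0)-\operatorname{tr}W(a_0-y)-\langle\xi,y\rangle .$$
After translating $\xi$ by a polynomial in $(a_0,y)$, and changing its sign if necessary, this becomes $\mathcal W=\langle\xi,y\rangle$. The point $P$ is critical, so it has $\xi=y=0$. Lemmas 2.1 and 2.2 give $\phi(P)=q^{c_i}$.

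Now let $W$ be infinite. Let $W_n$ be its truncation in length $n$, with associated function $\phi_n$. On a nilpotent module of dimension $r$, all paths of length at least $r$ act by zero. Hence a model for $W$ is a model for $W_n$ when $n$ is large. For the same reason, $Z^1(M,N)$ is the same for $W$ and $W_n$ when $n$ is large.

Each instance of (a)–(d) is thus a polynomial equation over $\mathbb Z$ in finitely many values, and $\phi_n$ satisfies it for all large $n$. Let $\phi(M)$ be the class of $(\phi_n(M))_n$ in a nonprincipal ultrapower of $\mathbb C$. Then all the equations hold. The values generate a countable field of characteristic zero, which we embed in $\mathbb C$. ∎

For a model $M$, define
$$w(M)=v^{\kappa(M,M)}\phi(M).$$
By (a), (3.3) and the bilinearity of $\kappa$,
$$q^{-\chi_{\le1}(M,N)}\operatorname*{Av}_{\beta\in Z^1(M,N)}w(E_\beta)=v^{-\chi(M,N)}\,w(M)\,w(N). \tag{4.1}$$

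**Acyclic quotients do not change $w$.** If $M$ is acyclic, then (b) and (4.1) give $w(E_\beta)=w(M)w(N)$. Also $w(M)=w(M_0)$, and $M_0$ is a direct sum of complexes $P$ as in (c).

For such a $P$, the spaces $\mathsf C^{n}(P,P)$ vanish for $n<-1$. For $n=-1,0,1$ their dimensions are $d_i$, $2d_i+c_i$ and $d_i+3c_i$. Hence $\kappa(P,P)=-2c_i$ and $w(P)=1$. It follows that $w(M)=1$. Thus $w(E)=w(N)$ whenever $N\subset E$ are models and $E/N$ is acyclic.

**The function $w$ descends to $\mathcal D$.** Let $f:E\to E'$ be an isomorphism in $\mathcal D$ between models. By Lemma 3.1, the class
$$(\mathrm{id},f)\in\operatorname{Ext}^1(E[1],E\oplus E')$$
is represented by a model $T\supset E\oplus E'$. The quotients $T/E'$ and $T/E$ are cones of $\mathrm{id}$ and of $f$, so both are acyclic. Therefore $w(E)=w(T)=w(E')$.

Finally, $Z^1(M,N)\to\operatorname{Ext}^1(M,N)$ is a linear surjection, so the two averages agree. Equation (4.1) now says that $\int(u_Mu_N)=\int u_M\cdot\int u_N$. If $c_i=0$, then $\kappa(S_i[n],S_i[n])=d_i$, so $w(S_i[n])=v_i$. This proves Theorem A. ∎

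**Examples.**

1. If $W=0$ and $M$ is concentrated in degree zero, then $\mathcal W=0$. So $w(M)=v^{\langle M,M\rangle}$ for the hereditary Euler form. Thus $\int$ extends Reineke's map, and in the acyclic case $X_{f,m}$ is the character of Qin and Rupel on modules.
2. For the oriented triangle with $W=abc$, Lemmas 2.1 and 2.2 give $w(S_1\oplus S_2\oplus S_3)=2q-q^2$. So the weights need not be powers of $v$.
3. On the same quiver, $W=0$ and $W=(abc)^p$ define the same algebra $\Gamma$. The module of dimension $(1,1,1)$ with $(a,b,c)=(1,1,0)$ gets weight $1$ from the first potential. It gets weight $0$ from the second, by Lemma 2.1 and because $z\mapsto z^p$ is a universal homeomorphism. So an integration map need not be determined by its restriction to $\mathcal H^{\rm sph}$, and Theorem B(2) fails in general for the whole of $\mathcal H$.

## 5. The cluster variety

From now on, $\Gamma$ is completed and $A$ has no loops or 2-cycles.

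A *cluster heart* is the heart $\mathcal B$ of a bounded t-structure on $\mathcal D$ with the following properties. It has finite length, its simples $T_i$ are indexed by $I$, and $\operatorname{End}T_i\cong k_i$. Moreover, for all $i,j$, including $i=j$, one of $\operatorname{Ext}^1(T_i,T_j)$ and $\operatorname{Ext}^1(T_j,T_i)$ vanishes. The standard heart $\mathcal A$ is an example.

For a cluster heart put $b_{ij}=-\chi(T_i,T_j)/d_i$. The Calabi–Yau property gives $\dim_{k_i}\operatorname{Ext}^1(T_i,T_j)=[b_{ij}]_+$.

We recall simple tilts [KS, §8.1; KoY, §7.2]. Fix $S=T_r$, and let $S^\perp=\{E\in\mathcal B:\operatorname{Hom}(S,E)=0\}$. The extension closure $\mu_r^+\mathcal B$ of $S^\perp$ and $S[-1]$ is a heart of finite length. Its simples are $T'_r=S[-1]$ and the universal extensions
$$0\to T_j\to T'_j\to S^{[b_{rj}]_+}\to0\qquad(j\ne r),$$
which satisfy $\operatorname{End}T'_j\cong\operatorname{End}T_j$. The dual operation $\mu^-_r$ is inverse to $\mu_r^+$. A heart is *reachable* if it is joined to $\mathcal A$ by a chain of cluster hearts related by such tilts.

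For $M\in\mathcal B$, put $\bar u_M=u_M/|\operatorname{Aut}M|$. By Riedtmann's formula, the coefficient of $\bar u_E$ in $\bar u_M\bar u_N$ counts the subobjects of $E$ isomorphic to $N$ with quotient isomorphic to $M$. For a class $\mathcal C\subset\mathcal B$, let $\mathbf 1_{\mathcal C}=\sum_{M\in\mathcal C}\bar u_M$. This formal series has finitely many terms in each degree.

**Proof of Theorem B.** Let $S=T_r$ be simple in a cluster heart. Then $\operatorname{Ext}^n(S,S)$ is $k_r$ for $n=0,3$, and is zero otherwise. The definition of the product gives
$$u_{S[1]}u_S=u_{S\oplus S[1]}+q_r-1,\qquad u_Su_{S[1]}=q_r\,u_{S\oplus S[1]}.$$
So in any quotient in which $u_S$ and $u_{S[1]}$ commute,
$$u_Su_{S[1]}=q_r. \tag{5.1}$$
The same holds for every shift of $S$.

*Part (2).* By (5.1), the quotient in question is spanned by the ordered Laurent monomials in the $u_{S_i}$. By Theorem A, these map to a basis of $\mathbb T$.

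*Part (1).* Assume the statement for $\mathcal B$. We prove it for a cluster heart $\mu^+_r\mathcal B$. The case of $\mu_r^-\mathcal B$ is dual.

Put $x=x^{[S]}$. Since $u_S^n=q_r^{-n(n-1)/2}u_{S^n}$, we have
$$\int\mathbf 1_{\operatorname{add}S}=\mathbb E_r(x):=\sum_{n\ge0}\frac{v_r^{n^2}x^n}{|GL_n(k_r)|},\qquad\mathbb E_r(q_rx)=(1+v_rx)\,\mathbb E_r(x). \tag{5.2}$$

Let $T=T_j$ with $n=b_{rj}>0$. Let $\mathcal E\subset\mathcal B$ consist of the objects with one composition factor $T$ and all others $S$. Since $\operatorname{Ext}^1(T,S)=0$, each has a unique subobject isomorphic to $T$. Using the torsion pair $(\operatorname{add}S,S^\perp)$, we get
$$\mathbf 1_{\operatorname{add}S}\,\bar u_T=\mathbf 1_{\mathcal E}=\mathbf 1_{\mathcal E\cap S^\perp}\mathbf 1_{\operatorname{add}S}.$$

An extension of $S^n$ by $T$ lies in $S^\perp$ exactly when the connecting map $\operatorname{Hom}(S,S^n)\to\operatorname{Ext}^1(S,T)$ is injective. It is then the universal extension. Hence $\bar u_{T'_j}$ is the component of degree $[T]+n[S]$ of
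$$\mathbf 1_{\operatorname{add}S}\,\bar u_T\,\mathbf 1_{\operatorname{add}S}^{-1}.$$
In particular, it is a polynomial in $u_S$ and $u_T$. Dually, $u_T$ is a polynomial in $u_{S[-1]}$ and $u_{T'_j}$. The shift is an automorphism of $\mathcal H$, so both hearts give the same subalgebra.

We have $x\,x^{[T]}=q_r^nx^{[T]}x$, and so
$$\mathbb E_r(x)\,x^{[T]}\,\mathbb E_r(x)^{-1}=x^{[T]}\prod_{s=1}^n(1+v_r^{2s-1}x).$$
The top term is $v_r^{n^2}x^{[T]}x^n=x^{[T'_j]}$. Hence $w(T'_j)=w(T)=v_j$. By (5.1), all shifts of $T'_j$ have the same weight.

*Part (3).* Put $x_j=x^{[T_j]}$ and $x'_j=x^{[T'_j]}$. Formula (5.2) gives
$$\mathbb E_r(x_r)^{-1}x'_j\,\mathbb E_r(x_r)=\begin{cases}x_r^{-1}&j=r,\\ x_j\prod_{s=1}^{b_{rj}}(1+v_r^{1-2s}x_r^{-1})^{-1}&j\ne r,\ b_{rj}\ge0,\\ x_j\prod_{s=1}^{-b_{rj}}(1+v_r^{1-2s}x_r)&j\ne r,\ b_{rj}\le0.\end{cases}$$
This is the quantum mutation of [FG, §3], whose parameter at the vertex $r$ is our $v_r^{-1}$. ∎

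## 6. The quantum cluster character

Choose a total order on the group $L$ for which the columns of $\tilde B$ are positive. This is possible because $\tilde B$ is injective. All series below lie in the associated Malcev–Neumann skew field, which contains the fraction field of $\mathbb T_L$.

Put $\operatorname{Quot}_f=\sum_{U\subset C_f}u_{C_f/U}$. For a basis element $[f,m]$ we have
$$X^mx^\gamma=q^{g_f(\gamma)}x^\gamma X^m,\qquad X_{f,m}=\Bigl(\int\operatorname{Quot}_f\Bigr)X^m. \tag{6.1}$$

### 6.1. Proof of Theorem C(1)

By (6.1) and Theorem A, it suffices to prove the following identity in $\mathcal H$:
$$\operatorname*{Av}_h\operatorname{Quot}_{f_h}=\sum_{V,V'}q^{g_f(V')}u_Vu_{V'}. \tag{6.2}$$
Here $V$ and $V'$ run through the quotients of $C_f$ and $C_{f'}$, indexed by their kernels.

A submodule of finite codimension in $P_0\oplus P'_0$ is the same as a triple $(U,U',\theta)$, where $U\subset P_0$ and $U'\subset P'_0$ have finite codimension and $\theta\in\operatorname{Hom}(U,P_0'/U')$. The submodule is
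$$\{(y,y'):y\in U,\ \theta(y)=y'\bmod U'\}.$$
Put $V=P_0/U$ and $V'=P'_0/U'$. The quotient by this submodule is an extension of $V$ by $V'$. Up to sign, its class is the image of $\theta$ in the exact sequence
$$0\to\operatorname{Hom}(V,V')\to\operatorname{Hom}(P_0,V')\to\operatorname{Hom}(U,V')\to\operatorname{Ext}^1(V,V')\to0 .$$
So the sum over all $\theta$ of the basis elements of these quotients is $|\operatorname{Hom}(P_0,V')|\,u_Vu_{V'}$.

The submodule contains the image of $f_h$ exactly when
$$U\supset\operatorname{im}f,\qquad U'\supset\operatorname{im}f',\qquad \theta f=h\bmod U'.$$
Since $P_1$ is projective, the last condition holds with probability $|\operatorname{Hom}(P_1,V')|^{-1}$, whatever $\theta$ is. This proves (6.2). ∎

### 6.2. Seeds and torsion classes

This subsection adapts the method of Nagao [Na]; see also [Ke2, §§6–7].

For a torsion pair $(\mathcal T,\mathcal F)$ in $\mathcal A$, let $\mathcal A_{\mathcal T}$ be the heart generated by $\mathcal F$ and $\mathcal T[-1]$. These are exactly the bounded hearts whose objects have cohomology in degrees $0$ and $1$.

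Suppose that $\mathcal A_{\mathcal T}$ is a cluster heart. Each simple $T_r$ lies in $\mathcal F$ or in $\mathcal T[-1]$. Put $\epsilon=+$ in the first case and $\epsilon=-$ in the second. Then $\mu_r^\epsilon\mathcal A_{\mathcal T}$ again lies in degrees $0,1$, so it is $\mathcal A_{\mathcal T'}$ for a torsion class $\mathcal T'$.

If $\epsilon=+$, then $\mathcal T'$ consists of the modules whose $\mathcal T$-torsion-free quotient lies in $\operatorname{add}T_r$. Hence
$$\mathbf 1_{\mathcal T'}=\mathbf 1_{\operatorname{add}T_r}\mathbf 1_{\mathcal T}. \tag{6.3}$$
A step with $\epsilon=-$ is the reverse of such a step.

Starting from $\mathcal T=0$, a sequence of vertices thus produces a sequence of hearts. We call it *admissible* if they are all cluster hearts. Put $\mathbb E_{\mathcal C}=\int\mathbf 1_{\mathcal C}$ for $\mathcal C\subset\mathcal A$.

**Lemma 6.1.** *Let an admissible sequence end at $\mathcal T$, and let $(T_j)$ be the simples of $\mathcal A_{\mathcal T}$. There is a basis $(e_i^{\mathcal T})$ of $L$ with $\lambda(\tilde B[T_j],e^{\mathcal T}_i)=d_j\delta_{ij}$ and the following properties. The mutated exchange matrix is given by $\tilde B[T_j]=\sum_ib_{ij}e_i^{\mathcal T}$, and the mutated quantum cluster variables are*
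$$\mathbb E_{\mathcal T}^{-1}X^{e_i^{\mathcal T}}\mathbb E_{\mathcal T}.$$

*Proof.* We use induction and omit the superscript. For a step at $r$ with sign $\epsilon$, we have
$$[T'_r]=-[T_r],\qquad [T'_j]=[T_j]+[\epsilon b_{rj}]_+[T_r]\quad(j\neq r).$$
Put $e'_r=-e_r+\sum_i[-\epsilon b_{ir}]_+e_i$, and $e'_i=e_i$ for $i\ne r$. The identity $d_jb_{jr}=-d_rb_{rj}$ gives $\lambda(\tilde B[T'_j],e'_i)=d_j\delta_{ij}$.

In the new basis, row $r$ and column $r$ of the matrix change sign. The other entries become
$$b_{ij}+b_{ir}[\epsilon b_{rj}]_++[-\epsilon b_{ir}]_+b_{rj}.$$
This is matrix mutation.

By (6.3), (5.2) and Theorem B(1), we have $\mathbb E_{\mathcal T'}=D\,\mathbb E_{\mathcal T}$ with $D=\mathbb E_r(x^{\epsilon[T_r]})^\epsilon$. The element $D$ commutes with $X^{e_i}$ for $i\ne r$. By (5.2),
$$D^{-1}X^{e'_r}D=X^{e'_r}+X^{e'_r+\epsilon\tilde B[T_r]}=X^{-e_r+\sum_i[b_{ir}]_+e_i}+X^{-e_r+\sum_i[-b_{ir}]_+e_i}.$$
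This is the exchange relation of [BZ]. ∎

Call a presentation $f$ *adapted* to $\mathcal T$ if $C_f\in\mathcal T$ and the map $\operatorname{Hom}(P_0,V)\to\operatorname{Hom}(P_1,V)$ is onto for every $V\in\mathcal T$. Consider the cone of real linear forms on $\mathbb Z^I$
$$\Sigma=\{g:g(T_j)\le0\text{ for all }j\}=\{g:g\ge0\text{ on }\mathcal T,\ g\le0\text{ on }\mathcal F\}.$$
If $f$ is adapted, then $g_f\in\Sigma$. Indeed, $g_f(V)\le\dim\operatorname{Hom}(C_f,V)$ for all $V$, with equality on $\mathcal T$.

**Lemma 6.2.** *In the situation of Lemma 6.1, every $g\in\Sigma$ with $g(S_i)\in d_i\mathbb Z$ for all $i$ equals $g_f$ for an adapted presentation $f$.*

*Proof.* We use the following facts about a basic two-term silting complex $f$ over a finite-dimensional algebra $\Lambda$ with $n$ simples. They hold over any field.

* The complex $f$ has $n$ indecomposable summands, whose classes form a basis of $K_0(\operatorname{proj}\Lambda)$. The modules $V$ for which $\operatorname{Hom}(f,V)$ is onto form the torsion class $\mathcal T_f=\operatorname{Fac}C_f$ [AIR, §§3, 5].
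* Any $n-1$ of the summands belong to a second such complex, with a different torsion class [AIR, §3].
* A torsion class that covers, or is covered by, some $\mathcal T_f$ is again of this form [DIJ, Theorem 3.1].

Let $\mathfrak m$ be the arrow ideal of $J$. By the description of $\mathcal T'$ above, some power $\mathfrak m^{N-1}$ annihilates all the torsion classes along the sequence. Regard them as torsion classes for $\Lambda=J/\mathfrak m^N$.

In a step with $\epsilon=+$, a torsion class strictly containing $\mathcal T$ and contained in $\mathcal T'$ contains $T_r$, so it equals $\mathcal T'$. Thus consecutive classes form a covering pair. Since $0=\mathcal T_{\Lambda[1]}$, induction gives $\mathcal T=\mathcal T_f$ for a silting complex $f=f_1\oplus\dots\oplus f_n$.

Lift each $f_i$ to a map of projective $J$-modules. By Nakayama's lemma its cokernel is unchanged, because $\mathfrak m^{N-1}$ annihilates the cokernel over $\Lambda$. So the lifts are adapted. The cone $\Sigma'$ spanned by the $g_{f_i}$ therefore lies in $\Sigma$.

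Suppose that a facet of $\Sigma'$ contains an interior point $g$ of $\Sigma$. Then $g>0$ on the nonzero objects of $\mathcal T$, and $g<0$ on those of $\mathcal F$. The facet also belongs to a second silting complex, with torsion pair $(\mathcal T'',\mathcal F'')$ in $\operatorname{mod}\Lambda$. We have $g\ge0$ on $\mathcal T''$ and $g\le0$ on $\mathcal F''$. Hence $\mathcal T\cap\mathcal F''=0=\mathcal T''\cap\mathcal F$. This forces $\mathcal T''=\mathcal T$, a contradiction.

So the boundary of $\Sigma'$ lies in the boundary of $\Sigma$, and $\Sigma'=\Sigma$. The $g_{f_i}$ form a basis of the lattice $\{g:g(S_i)\in d_i\mathbb Z\}$. Direct sums of the $f_i$ therefore give the required presentations. ∎

**Proof of Theorem C(2).** By Lemma 6.1, a cluster monomial of the seed has the form $\mathbb E_{\mathcal T}^{-1}X^m\mathbb E_{\mathcal T}$, where $g=\lambda(m,\tilde B-)$ lies in $\Sigma$. Compatibility gives $g(S_i)\in d_i\mathbb Z$. Choose an adapted $f$ with $g_f=g$.

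Given a map $C_f\to V$, the module $V$ lies in $\mathcal T$ if and only if the cokernel does. Counting such maps by their images gives
$$\mathbf 1_{\mathcal T}\operatorname{Quot}_f=\sum_{V\in\mathcal T}|\operatorname{Hom}(C_f,V)|\,\bar u_V=\sum_{V\in\mathcal T}q^{g(V)}\bar u_V .$$
Integrate and use (6.1). The result is $\mathbb E_{\mathcal T}X_{f,m}=X^m\mathbb E_{\mathcal T}$. ∎

### 6.3. Proof of Theorem C(3)

Let $[f,m]$ be arbitrary. By Lemma 6.1, we must show that
$$Z=\mathbb E_{\mathcal T}X_{f,m}\mathbb E_{\mathcal T}^{-1}$$
is a finite sum. We bound its support from two sides, an idea also used in [Qi2].

Put $\nu P=\operatorname{Hom}_k(\operatorname{Hom}_J(P,J),k)$, and let $K$ be the kernel of $\nu f:\nu P_1\to\nu P_0$. The module $K$ may be infinite-dimensional. For $V\in\mathcal A$, however, $\operatorname{Hom}(V,K)$ is dual to the cokernel of $\operatorname{Hom}(P_0,V)\to\operatorname{Hom}(P_1,V)$. It is therefore finite, and
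$$|\operatorname{Hom}(C_f,V)|=q^{g_f(V)}\,|\operatorname{Hom}(V,K)|.$$

Put $\operatorname{Sub}_f=\sum_Vu_V$, where $V$ runs through the finite-dimensional submodules of $K$. Counting maps by their images gives
$$\sum_V|\operatorname{Hom}(C_f,V)|\,\bar u_V=\mathbf 1_{\mathcal A}\operatorname{Quot}_f,\qquad\sum_V|\operatorname{Hom}(V,K)|\,\bar u_V=\operatorname{Sub}_f\mathbf 1_{\mathcal A}.$$
Integrating and using (6.1), we obtain
$$\mathbb E_{\mathcal A}X_{f,m}=X^m\Bigl(\int\operatorname{Sub}_f\Bigr)\mathbb E_{\mathcal A}.$$
Since $\mathbb E_{\mathcal A}=\mathbb E_{\mathcal F}\mathbb E_{\mathcal T}$, this becomes
$$Z=\mathbb E_{\mathcal F}^{-1}\,X^m\Bigl(\int\operatorname{Sub}_f\Bigr)\mathbb E_{\mathcal F}. \tag{6.4}$$

Suppose that $X^{m+\tilde B\gamma}$ occurs in $Z$. By the definition of $Z$, the vector $\gamma$ is the class of a quotient of $C_f$ plus the class of an object of $\mathcal T$. Hence
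$$\gamma=\alpha-\sum_jn_j[T_j],\qquad n_j\in\mathbb N,$$
with $\alpha$ in a fixed finite set. By (6.4), we also have $\gamma=[V]+[F]$ with $V\subset K$ and $F\in\mathcal F$.

By Lemma 6.2, there is an adapted presentation $f_0$ such that $g_0=g_{f_0}$ is negative on every $T_j$. Then
$$g_0(\gamma)\le g_0(V)\le\dim\operatorname{Hom}(C_{f_0},V)\le\dim\operatorname{Hom}(C_{f_0},K)<\infty .$$
The last bound does not depend on $\gamma$, so it bounds every $n_j$. Thus $Z$ is a finite sum. This completes the proof of Theorem C. ∎

## References

[AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).

[BR] A. Berenstein, D. Rupel, *Quantum cluster characters of Hall algebras*, Selecta Math. 21 (2015).

[BZ] A. Berenstein, A. Zelevinsky, *Quantum cluster algebras*, Adv. Math. 195 (2005).

[Da1] B. Davison, *Orientation data in motivic Donaldson–Thomas theory*, arXiv:1006.5475.

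[Da2] B. Davison, *Positivity for quantum cluster algebras*, Ann. of Math. 187 (2018).

[De1] P. Deligne, *Le formalisme des cycles évanescents*, SGA 7, Exposé XIII.

[De2] P. Deligne, *Cohomologie étale* (SGA 4½), Lecture Notes in Math. 569.

[DIJ] L. Demonet, O. Iyama, G. Jasso, *τ-tilting finite algebras, bricks, and g-vectors*, IMRN (2019).

[DM] B. Davison, S. Meinhardt, *Donaldson–Thomas theory for categories of homological dimension one with potential*, arXiv:1512.08898.

[DWZ] H. Derksen, J. Weyman, A. Zelevinsky, *Quivers with potentials and their representations I*, Selecta Math. 14 (2008).

[DXZ] M. Ding, F. Xu, H. Zhang, *Acyclic quantum cluster algebras via Hall algebras of morphisms*, arXiv:1903.00864.

[Ef] A. Efimov, *Quantum cluster variables via vanishing cycles*, arXiv:1112.3601.

[Fe] J. Fei, *Counting using Hall algebras III. Quivers with potentials*, arXiv:1307.2667.

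[FG] V. Fock, A. Goncharov, *Cluster ensembles, quantization and the dilogarithm*, Ann. Sci. ENS 42 (2009).

[FPZ] C. Fu, L. Peng, H. Zhang, *Quantum cluster characters of Hall algebras revisited*, arXiv:2005.10617.

[FZ] C. Fu, H. Zhang, *Acyclic quantum cluster algebras via Hall algebras associated to cluster categories*, arXiv:2609.14388.

[Gi] V. Ginzburg, *Calabi–Yau algebras*, arXiv:math/0612139.

[Il] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994).

[Ke1] B. Keller, *Deformed Calabi–Yau completions*, with an appendix by M. Van den Bergh, J. reine angew. Math. 654 (2011).

[Ke2] B. Keller, *Cluster algebras and derived categories*, arXiv:1202.4161.

[KoY] S. Koenig, D. Yang, *Silting objects, simple-minded collections, t-structures and co-t-structures for finite-dimensional algebras*, Doc. Math. 19 (2014).

[KS] M. Kontsevich, Y. Soibelman, *Stability structures, motivic Donaldson–Thomas invariants and cluster transformations*, arXiv:0811.2435.

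[KY] B. Keller, D. Yang, *Derived equivalences from mutations of quivers with potential*, Adv. Math. 226 (2011).

[KYZ] B. Keller, D. Yang, G. Zhou, *The Hall algebra of a spherical object*, arXiv:0810.5546.

[La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

[Lê] Lê Quy Thuong, *Proofs of the integral identity conjecture over algebraically closed fields*, Duke Math. J. 164 (2015).

[Mo] S. Mozgovoy, *On the motivic Donaldson–Thomas invariants of quivers with potentials*, Math. Res. Lett. 20 (2013).

[Na] K. Nagao, *Donaldson–Thomas theory and cluster algebras*, Duke Math. J. 162 (2013).

[NP] J. Nicaise, S. Payne, *A tropical motivic Fubini theorem with applications to Donaldson–Thomas theory*, Duke Math. J. 168 (2019).

[Qi1] F. Qin, *Quantum cluster variables via Serre polynomials*, J. reine angew. Math. 668 (2012).

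[Qi2] F. Qin, *Bases for upper cluster algebras and tropical points*, J. Eur. Math. Soc. 26 (2024).

[Re] M. Reineke, *The Harder–Narasimhan system in quantum groups and cohomology of quiver moduli*, Invent. Math. 152 (2003).

[Ri] T. Richarz, *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom. 28 (2019).

[Ru] D. Rupel, *Quantum cluster characters for valued quivers*, Trans. Amer. Math. Soc. 367 (2015).

[SXX] C. Shen, J. Xiao, F. Xu, *A geometric realization of quantum cluster characters and multiplication formula*, arXiv:2611.36913.

[To] B. Toën, *Derived Hall algebras*, Duke Math. J. 135 (2006).

[XX] J. Xiao, F. Xu, *Hall algebras associated to triangulated categories*, Duke Math. J. 143 (2008).
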